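# The Vlasov–Poisson–Boltzmann system in non-convex domains: uniqueness and global stability for Cercignani–Lampis walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Vlasov–Poisson–Boltzmann system is well posed in every bounded $C^3$ domain, with no convexity assumption. The wall obeys the Cercignani–Lampis law with arbitrary accommodation coefficients, diffuse reflection included, and may be an insulator or a conductor. Large Lipschitz data give unique local solutions for every positive Lipschitz wall temperature. For an isothermal wall, data near the Maxwellian give unique global solutions that converge exponentially. Uniqueness holds among all weak solutions bounded by a Gaussian. Since solutions in non-convex domains can be discontinuous, we replace derivative estimates by a Morrey estimate on their local oscillation.

## 1. Introduction

### 1.1. The problem

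Let $\Omega\subset\mathbb R^3$ be bounded, open and connected, with $C^3$ boundary and outer normal $n$. We study

$$\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=Q(F,F),\qquad F|_{t=0}=F_0, \tag{1.1}$$

$$E=-\nabla\phi,\qquad -\Delta\phi=\rho_F-\bar\rho_F,\qquad \rho_F=\int F\,dv. \tag{1.2}$$

Here $\bar\rho_F$ is the mean of $\rho_F$ over $\Omega$, which is constant in time. On $\partial\Omega$ we impose either $\partial_n\phi=0$ (insulator) or $\phi=0$ (conductor).

The collision operator is $Q(F,G)=Q^+(F,G)-\nu[F]G$, where

$$Q^+(F,G)=\iint B\,F(v_*')G(v')\,d\omega\,dv_*,\qquad \nu[F]=\iint B\,F(v_*)\,d\omega\,dv_*,$$

$v'=v+((v_*-v)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. We take cutoff hard potentials:

$$B=|v-v_*|^\gamma q_0\Big(\frac{v-v_*}{|v-v_*|}\cdot\omega\Big),\qquad 0\le\gamma\le1,\qquad 0<q_0(s)\le C|s|\quad(s\ne0).$$

Let $\Gamma_\pm=\{(x,v)\in\partial\Omega\times\mathbb R^3:\pm n\cdot v>0\}$. The Cercignani–Lampis (CL) condition [7] is

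$$F=\mathcal RF\ \text{ on }\Gamma_-,\qquad \mathcal RF(t,x,v)=\int k(x,u,v)F(t,x,u)(n\cdot u)_+\,du, \tag{1.3}$$

$$k=\frac{I_0\big(\sqrt{1-r_\perp}\,u_\perp v_\perp/(r_\perp T_w)\big)}{2\pi T_w^2\,r_\perp r_\parallel(2-r_\parallel)}\exp\Big(-\frac{v_\perp^2+(1-r_\perp)u_\perp^2}{2T_wr_\perp}-\frac{|v_\parallel-(1-r_\parallel)u_\parallel|^2}{2T_wr_\parallel(2-r_\parallel)}\Big).$$

Here $v_\perp=v\cdot n$, $v_\parallel=v-v_\perp n$ and $I_0(y)=\pi^{-1}\int_0^\pi e^{y\cos s}ds$. The wall temperature $T_w(x)$ is positive and Lipschitz. The constants $r_\perp\in(0,1]$ and $r_\parallel\in(0,2)$ are arbitrary. Diffuse reflection is the case $r_\perp=r_\parallel=1$.

A **solution** on $[0,T]$ is a distributional solution with $0\le F\le Ke^{-b|v|^2}$ for some $K,b>0$, whose traces satisfy the initial and boundary conditions. Traces are understood in the sense of Green's formula; see [19] and §2.3. No regularity is required.

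### 1.2. Previous results

Mischler [19] constructed renormalized solutions in bounded domains, without uniqueness. Cao and Kim [4] describe the construction of a unique, asymptotically stable global solution in general domains as "a challenging open problem for any boundary condition". The best results I know are the following.

- Cao, Kim and Lee [5] solved this problem in **uniformly convex** domains, for diffuse reflection and an insulating wall. Li and Wang [17] treated soft potentials.
- Chen, Kim and Li [10] obtained **local** solutions for the CL condition in uniformly convex domains, assuming
$$\frac{\min T_w}{\max T_w}>\max\Big(\frac{1-r_\parallel}{2-r_\parallel},\frac{\sqrt{1-r_\perp}-(1-r_\perp)}{r_\perp}\Big). \tag{1.4}$$
- For conducting walls, Cao and Kim [4] obtained local solutions, and Chen and Jin [9] obtained stable steady states with inflow data. Both use convexity and a strict sign of $E\cdot n$ on the wall.
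- Even without a field, Chen's global nonlinear result for the CL condition [8] requires $r_\perp$ and $r_\parallel$ close to $1$. Bernou [1] treated general coefficients for free transport and linear models.

The obstruction in non-convex domains is that grazing trajectories carry discontinuities into the interior [16]. The uniqueness proofs of [5, 10] need $\nabla_vF\in L^3_xL^{1+}_v$, which excludes such jumps. Without a field, $BV$ regularity is known [14]. A $BV$ bound alone does not close the $L^1$ stability estimate, because the $L^1$ norm of the charge does not control the supremum of the field.

### 1.3. New results

Fix $0<b_1<b_0<1/(2\max T_w)$. We consider data with

$$F_0\ge0,\qquad F_0+|\nabla_{x,v}F_0|\le Ae^{-b_0|v|^2}. \tag{1.5}$$

No compatibility with the boundary condition is assumed.

**Theorem 1 (large data).** *For every $A$ there is $T>0$ such that each datum (1.5) gives a solution of (1.1)–(1.3) on $[0,T]$ with*

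$$F\le Ce^{-b_1|v|^2},\qquad \|\rho_F(t)\|_{C^{1/8}(\bar\Omega)}\le Ct^{-1/8}.$$

*It is the only solution with this datum. More generally, let $\tilde F\le Ke^{-b|v|^2}$ be any solution with $|\tilde F_0-F_0|\le\delta e^{-b|v|^2}$ and $\delta\le1$. Then, on the common interval of existence,*

$$\|F(t)-\tilde F(t)\|_{L^1}+\|E(t)-\tilde E(t)\|_\infty\le C\delta^{c}, \tag{1.6}$$

*where $C,c>0$ depend on $\tilde F$ only through $K$ and $b$.*

**Theorem 2 (global stability).** *Let $T_w\equiv1$, $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\frac14<b_1<b_0<\frac12$. There are $C,\lambda>0$, and for every $A$ there is $\delta_0>0$, with the following property. If $F_0$ satisfies (1.5), $\iint F_0=|\Omega|$, and*

$$|F_0-\mu|\le\delta e^{-b_0|v|^2}\quad\text{with }0<\delta\le\delta_0,$$

*then (1.1)–(1.3) has a global solution, and*

$$\|e^{b_1|v|^2}(F(t)-\mu)\|_\infty+\|E(t)\|_\infty\le C\delta e^{-\lambda t}.$$

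*On every bounded time interval this solution is unique and satisfies (1.6).*

Thus convexity, the restriction (1.4) and the sign condition on the field are all removed, and the CL problem is solved globally for all accommodation coefficients. To my knowledge, both theorems are new in non-convex domains already for diffuse reflection, and Theorem 2 is new for CL walls already in a ball.

The results have three limitations. The data are Lipschitz, whereas [5, 10] use weighted $W^{1,p}$ data. The dependence on the data in (1.6) is only Hölder. The global theorem requires a constant wall temperature.

### 1.4. Method

Let $G_\varepsilon$ be the largest difference between the value of one solution at a point and the values of another within distance $\varepsilon$. If their data and fields differ by at most $\varepsilon$, we prove

$$\int_{B_r\cap\Omega}\int G_\varepsilon\,dv\,dx\lesssim\varepsilon r^2 .$$

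This bound allows jumps across hypersurfaces. It also controls the Coulomb field up to one logarithm, so Osgood's lemma gives uniqueness. The same argument with other exponents shows that the density is Hölder continuous, and hence that the field is Lipschitz.

Integrated oscillations were used for discontinuous dynamical systems by Keller [15]. Log-Lipschitz uniqueness arguments for Vlasov–Poisson appear in Loeper [18]. The decay proof uses Guo's $L^2$–$L^\infty$ strategy [13] and the elliptic test functions of [12, 2]. The final interpolation between a decaying weak norm and a growing strong norm follows [5].

We write $\langle v\rangle=(1+|v|^2)^{1/2}$ and $\Phi(s)=s\log(e+1/s)$. Constants may depend on the domain, the two kernels and the Gaussian exponents.

## 2. Preliminaries

### 2.1. The field

The Dirichlet and Neumann Green functions of $\Omega$ satisfy the classical bounds $|\nabla_x^jG(x,y)|\lesssim|x-y|^{-1-j}$ for $j\le2$. We also use the $H^2$ and Schauder estimates [20].

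Extend the field (1.2) to $\mathbb R^3$ by a fixed higher-order reflection and a cutoff, and call the result $\mathbf E[F]$. With $E=\mathbf E[F]$ and $\rho=\rho_F-\bar\rho_F$, we have

$$\|E\|_\infty\lesssim\sup_{x\in\Omega}\int_\Omega\frac{|\rho(y)|}{|x-y|^2}dy, \tag{2.1}$$

$$|E(x)-E(y)|\lesssim\|\rho\|_\infty\Phi(|x-y|),\qquad\|E\|_{H^1}\lesssim\|\rho\|_2,\qquad\|E\|_{C^{1,1/8}}\lesssim\|\rho\|_{C^{1/8}}. \tag{2.2}$$

Comparing $\nabla E$ with difference quotients of step $l\in(0,1]$ gives

$$\operatorname{Lip}E\lesssim\|\rho\|_\infty\log(e+1/l)+l^{1/8}\|\rho\|_{C^{1/8}}. \tag{2.3}$$

### 2.2. The two kernels

The CL kernel is normalized: $\int k(x,u,v)(n\cdot v)_-\,dv=1$ [7, 10]. If $T_w=1$, the formula also gives $k(x,u,v)\mu(u)=k(x,v,u)\mu(v)$. Hence $\mathcal R\mu=\mu$ in that case.

**Lemma 2.1.** *Uniformly for $a$ in a compact subset of $(0,1/(2\max T_w))$, there are $C,c_0>0$ such that*

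$$k+|\nabla_{x,v}k|\le Ce^{-a|v|^2+a|u|^2}e^{-c_0(|u|^2+|v|^2)}.$$

*Here $\nabla_x$ is the tangential gradient.*

*Proof.* We have $I_0(y),|I_0'(y)|\le e^{|y|}$, and differentiation produces only polynomial factors. So it suffices to show that, for $|\varrho|<1$ and $s=1-\varrho^2$, the form

$$\frac{(v-\varrho u)^2}{2T_ws}-av^2+au^2$$

is positive definite on $\mathbb R^2$. This is then applied to $(|u_\perp|,|v_\perp|)$ with $\varrho=\sqrt{1-r_\perp}$, and to the tangential components with $\varrho=1-r_\parallel$.

Put $a'=2T_wa\in(0,1)$. After multiplication by $2T_ws$, the form becomes

$$(1-a's)v^2-2\varrho uv+(\varrho^2+a's)u^2.$$

Its diagonal entries are positive and its determinant is $a'(1-a')s^2>0$. ∎

The next lemma is a form of Grad's classical estimate.

**Lemma 2.2.** *Let $0<a<b$, $m=e^{-a|v|^2}$ and $M=e^{-b|v|^2}$. Then $Q^+(m,m)=m\nu[m]\lesssim\langle v\rangle^\gamma m$. For $g\ge0$,*

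$$Q^+(M,g)+Q^+(g,M)+M\nu[g]\lesssim m(v)\int\mathbf k(v,u)\frac{g(u)}{m(u)}du,$$

*where*

$$\mathbf k(v,u)=\frac{e^{-c|v-u|^2-c(v\cdot\varsigma)^2}}{|v-u|},\qquad\varsigma=\frac{v-u}{|v-u|},\qquad\int\mathbf k(v,u)\,du\lesssim\langle v\rangle^{-1}.$$

*The constants are locally uniform in $a$ and $b$.*

*Proof.* The first assertion follows from conservation of energy. For the second, write $v'=v+w_1$ and $v_*'=v+w_2$, so that $w_1\perp w_2$. In these Carleman variables,

$$B\,d\omega\,dv_*\lesssim(|w_1|^2+|w_2|^2)^{(\gamma-1)/2}\,\delta(w_1\cdot w_2)\,dw_1dw_2.$$

This measure is symmetric in $w_1$ and $w_2$. Integrating $M$ over the plane bounds both gain terms by $C\int|v-u|^{-1}e^{-b(v\cdot\varsigma)^2}g(u)\,du$. Now use

$$-b(v\cdot\varsigma)^2+a|v|^2-a|u|^2=-(b-a)(v\cdot\varsigma)^2-a(u\cdot\varsigma)^2,\qquad|v-u|=v\cdot\varsigma-u\cdot\varsigma.$$

The remaining term has kernel $C|v-u|^\gamma e^{-(b-a)|v|^2-a|u|^2}\lesssim\mathbf k$. Polar coordinates centred at $v$ give the bound on $\int\mathbf k\,du$. ∎

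### 2.3. Characteristics

Call a field on $[0,T]\times\mathbb R^3$ *admissible* if, uniformly in time, it is bounded, log-Lipschitz and bounded in $H^1$. Set it equal to zero at other times. The field of any solution is admissible by (2.1) and (2.2).

For an admissible field, the system $\dot X=V$, $\dot V=E(s,X)$ has a unique flow $Z=(X,V)$ on $\mathbb R^6$. The flow preserves Lebesgue measure, being a limit of the flows of mollified fields. We always continue trajectories through the wall.

Fix $d\in C^3(\mathbb R^3)$ with bounded derivatives and $|\nabla d|\le1$. We take it positive in $\Omega$, negative outside $\bar\Omega$, equal to the signed distance near $\partial\Omega$, and constant near infinity. Along a trajectory,

$$|(d\circ X)''|\le C|V|^2+\|E\|_\infty.$$

Taylor's formula gives the following *flight-time bound*. If $|(d\circ X)''|\le\kappa$ and the trajectory meets the wall at time $s$ with normal speed $q$, then

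$$X(s')\notin\partial\Omega\quad\text{for }0<|s'-s|<2q/\kappa. \tag{2.4}$$

Let $d\Gamma=|n\cdot v|\,dv\,dS\,dt$. Label trajectories by their position $z\in\mathbb R^6$ at any fixed time. Then, for Borel $\Psi\ge0$,

$$\int_{\mathbb R^6}\ \sum_{s\in[0,T]:\,X(s)\in\partial\Omega}\Psi(s,Z(s))\,dz=\int_{[0,T]\times\partial\Omega\times\mathbb R^3}\Psi\,d\Gamma. \tag{2.5}$$

To see this, consider first trajectories of bounded speed that touch the wall tangentially. Each spends time at least $\sqrt\eta$ in the set $\{|d|\lesssim\eta,\ |\nabla d\cdot v|\lesssim\sqrt\eta\}$, whose bounded-speed part has measure $O(\eta^{3/2})$. Letting $\eta\to0$ shows that these trajectories form a null set.

Next let $\Psi$ be continuous and compactly supported away from grazing velocities and from $t=0,T$. Extend it continuously off the wall. The sum in (2.5) is the bounded limit of $(2\eta)^{-1}\int1_{|d(X)|<\eta}|\nabla d\cdot V|\,\Psi\,ds$. Invariance of the measure and the coarea formula give (2.5) for such $\Psi$, and these functions determine both measures.

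Set $D=[0,T]\times((\Omega\times\mathbb R^3)\cup\Gamma_+)$. For $\xi=(t,x,v)\in D$, let $Z$ be the trajectory through $\xi$, and put

$$t_b=\sup\big(\{0\}\cup\{s\in[0,t):X(s)\notin\Omega\}\big),\qquad\xi_b=(t_b,x_b,v_b)=(t_b,Z(t_b)).$$

Thus $t_b$ is the time of entry. Call a subset of $D$ *full* if its complement is null in every slice $\{t\}\times\Omega\times\mathbb R^3$ and is $d\Gamma$-null on the boundary.

For a given admissible field, a nonnegative Gaussian-bounded $F$ solves (1.1), (1.3) if and only if it has a representative satisfying, on a full set,

$$F(\xi)=1_{t_b=0}F_0(Z(0))+1_{t_b>0}\mathcal RF(\xi_b)+\int_{t_b}^tQ(F,F)(s,Z(s))\,ds. \tag{2.6}$$

Indeed, bounded distributional solutions of a whole-space transport equation with a divergence-free Sobolev vector field of linear growth are transported by its flow [11]. Apply this to $\chi F$ for countably many cutoffs $\chi\in C_c^\infty(\Omega)$ exhausting $\Omega$. It follows that $F$ is absolutely continuous, with derivative $Q(F,F)$, along almost every trajectory segment in $\Omega$.

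Integrating the fundamental theorem of calculus over these segments and using (2.5) gives Green's formula. The traces are the limits at the ends of the segments. This proves the equivalence. It also gives Green's formula for smooth functions of $(t,x,v,F)$, and conservation of mass.

We will take pointwise suprema, so we fix a full Borel set $D_F$ such that, for every $\xi\in D_F$:

1. The identity (2.6) and the bounds on $F$ hold at $\xi$.
2. For almost every $s\in(t_b,t)$, we have $(s,Z(s))\in D_F$, and $(s,X(s),u)\in D_F$ for almost every $u$.
3. If $t_b>0$, then $(t_b,x_b,u)\in D_F$ for almost every outgoing $u$.

To construct it, start from a full set satisfying 1 and delete the points at which 2 or 3 fails relative to that set. By Fubini's theorem, invariance of the measure and (2.5), the remaining set is full. Repeat countably many times and intersect.

## 3. Bounded solutions in a given field

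Define

$$m_t(v)=e^{-b(t)\langle v\rangle^2},\qquad b(t)=b_1+\frac{b_0-b_1}{1+t}.$$

For a time interval $I$, let $\|F\|_I$ be the supremum of $|F|/m_t$ over the points of $D$ with $t\in I$. For a solution, the supremum is taken over $D_F$.

**Lemma 3.1.** *There is $C_*\ge1$ such that for every $K$ the following holds for all sufficiently small $\tau$, depending on $K$. Let $T_0\le K$, let $E$ be admissible with $\|E\|_\infty\le K$, and let $0\le F_1\le Km_{T_0}$. Then (1.1), (1.3) has a solution on $I=[T_0,T_0+\tau]$ with $F(T_0)=F_1$ and*

$$\|F\|_I\le C_*\|F_1/m_{T_0}\|_\infty.$$

*If $T_w=1$, then also*

$$\|F-\mu\|_I\le C_*\|(F_1-\mu)/m_{T_0}\|_\infty+C_K\sqrt\tau\,\|E\|_{L^\infty(I\times\mathbb R^3)}. \tag{3.1}$$

*Proof.* Here $T_0$ replaces $0$ in the definition of $t_b$. Along trajectories,

$$\frac d{ds}\log m_s(V)=-\dot b\,\langle V\rangle^2-2b\,V\cdot E. \tag{3.2}$$

On $I$ the right side is at least $2c_K\langle V\rangle^2-C_K$. For small $\tau$ and $s\le t$ it follows that

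$$m_s(V(s))\le2e^{-c_K(t-s)\langle v\rangle^2}m_t(v).$$

Consequently, for any source $S$,

$$\Big\|\int_{t_b}^tS(s,Z(s))\,ds\Big\|_I\le C_K\sqrt\tau\,\|S/\langle v\rangle\|_I. \tag{3.3}$$

Let $\mathcal BF(\xi)=1_{t_b>T_0}\mathcal RF(\xi_b)$. By Lemma 2.1,

$$\|\mathcal BF\|_I\le C\sup_{t\in I,\,y\in\partial\Omega}\int e^{-c_0|u|^2}\frac{|F(t,y,u)|}{m_t(u)}(n\cdot u)_+du,$$

with $C$ independent of $K$. Given $N$, the flight-time bound (2.4) shows that, for small $\tau$, $\mathcal BF$ vanishes at all outgoing points with $|u|\le N$ and $n\cdot u\ge1/N$.

Choosing $N$ large therefore gives $\|\mathcal B^2\|\le\frac12$. Hence $1-\mathcal B$ has a positive inverse, with norm bounded independently of $K$.

By (3.3) and Lemma 2.2, the map

$$F\mapsto(1-\mathcal B)^{-1}\Big[1_{t_b=T_0}F_1(Z(T_0))+\int_{t_b}^t\big(Q^+(|F|,|F|)-\nu[|F|]F\big)ds\Big]$$

is a contraction on the ball of radius $C_*\|F_1/m_{T_0}\|_\infty$, for a fixed large $C_*$ and small $\tau$. An integrating factor along each trajectory shows that the negative part of the fixed point satisfies $F_-\le\mathcal BF_-$. Thus $F_-=0$.

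If $T_w=1$, then $f=F-\mu$ satisfies the same boundary condition, with source $Q(f,F)+Q(\mu,f)+E\cdot v\,\mu$. The same linear estimates give (3.1). ∎

## 4. The oscillation estimate

For a field $E$, put

$$\Theta_E(T)=\int_0^T\big(\|E(s)\|_\infty+(1+s)^2\operatorname{Lip}E(s)\big)ds.$$

If $\Theta_E(T)\le\frac14$, the velocity changes by at most $\frac14$ along a trajectory. Moreover, two trajectories with $X_1(s)=X_2(s)$ satisfy

$$|X_1(t)-X_2(t)|\ge\tfrac23|t-s|\,|V_1(s)-V_2(s)|,\qquad s,t\in[-1,T+1]. \tag{4.1}$$

To prove this, let $Y=X_1-X_2$, $w=\dot Y(s)$ and $S=\sup_t|Y(t)|/|t-s|$. For $\sigma$ between $s$ and $t$ we have $|t-\sigma||\sigma-s|\le(1+\sigma)|t-s|$. Taylor's formula therefore gives $|Y(t)-(t-s)w|\le\frac14S|t-s|$. So $S\le\frac43|w|$, and (4.1) follows.

Throughout this section, $F$ and $\tilde F$ solve (1.1), (1.3) on $[0,T]$ with *given* admissible fields $E$ and $\tilde E$. We assume, for some $\Delta>0$,

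$$\begin{gathered}\Theta_E(T)\le\tfrac14,\qquad\|E\|_\infty\le K,\qquad F,\ \tilde F,\ |\nabla_{x,v}F_0|\le Ke^{-b|v|^2},\\ |F_0-\tilde F_0|\le\Delta e^{-b|v|^2},\qquad\int_0^T\|E-\tilde E\|_\infty\,ds\le\Delta.\end{gathered} \tag{4.2}$$

Neither $\tilde E$ nor $\tilde F_0$ need be Lipschitz.

For $\xi=(t,x,v)\in D_F$, define

$$G_\varepsilon(\xi)=\sup\Big\{|F(\xi)-\tilde F(\tilde\xi)|:\ \tilde\xi\in D_{\tilde F},\ \ \langle v\rangle|t-\tilde t|<\varepsilon,\ \ |x-\tilde x|<\varepsilon,\ \ |v-\tilde v|<\min(\varepsilon,1)\Big\}.$$

Set $G_\varepsilon=0$ off $D_F$. This function increases with $\varepsilon$. It is Borel, because suprema and infima of $\tilde F$ over these open neighbourhoods are semicontinuous in $\xi$.

We use two sets of exponents,

$$(p,\alpha,\beta)=(1,1,1)\quad\text{or}\quad(2,\tfrac34,\tfrac12),$$

and we put $\psi(t,r)=r^{3-\beta}(t+r)^{\beta-\alpha}$. In both cases $\alpha=(1+\beta)/2$. The symbol $M_T$ denotes a constant of the form $\exp(C(1+T)^C)$, with $C$ independent of $T$ and $\Delta$.

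**Proposition 4.1.** *Under (4.2), for all $\varepsilon\ge\Delta$, $t\in[0,T]$, $x_0\in\mathbb R^3$ and $r>0$,*

$$\int_{B_r(x_0)\cap\Omega}\Big(\int G_\varepsilon(t,x,v)\,dv\Big)^pdx\le M_T\,\varepsilon^\alpha\psi(t,r).$$

*Proof.* In this proof, $\lesssim$ allows constants $C(1+T)^C$. They never depend on $\Delta$ or on the parameter $\Lambda\ge1$ introduced below.

Fix $0<a<\min(b,1/(2\max T_w))$. Put $m=e^{-a|v|^2}$ and $M=e^{-(a+b)|v|^2/2}$. Then $\langle v\rangle e^{-b|v+w|^2}\lesssim M(v)$ for $|w|\le2$. With $c_0$ from Lemma 2.1, define

$$g_\varepsilon=e^{-\Lambda t}(G_\varepsilon/m)^p,\qquad \mathsf B_\varepsilon(t,y)=\int e^{-c_0|u|^2}g_{\langle u\rangle\varepsilon}(t,y,u)(n\cdot u)_+du\quad(y\in\partial\Omega).$$

We always have

$$g_\varepsilon\lesssim e^{-c|v|^2}. \tag{4.3}$$

**Step 1. Nearby trajectories.** Let $\xi,\tilde\xi$ be as in the definition of $G_\varepsilon$. Let $Z$ and $\tilde Z$ be their trajectories for $E$ and $\tilde E$ respectively. With $Y=X-\tilde X$, the function $y=|Y-s\dot Y|+|\dot Y|$ satisfies

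$$|\dot y|\le(1+s)^2(\operatorname{Lip}E)\,y+(1+s)\|E-\tilde E\|_\infty.$$

Also $|Z(\tilde t)-\tilde Z(\tilde t)|\le C\varepsilon$. Gronwall's inequality gives

$$|Z-\tilde Z|<\eta:=C(1+T)^2\varepsilon\quad\text{on }[-1,T+1], \tag{4.4}$$

where we take $C\ge2$.

Fix a small $\eta_0>0$. If $\eta>\eta_0$, then (4.3) gives $g_\varepsilon\lesssim\varepsilon^\alpha e^{-c|v|^2}$, which is all we will need. So assume $\eta\le\eta_0$.

Put $h=d\circ X$ and $\tilde h=d\circ\tilde X$. Choose $\kappa=C\langle v\rangle^2\ge1$ with $|h''|\le\kappa$, and let $\theta=\sqrt{\eta/\kappa}$, so that $\kappa\theta^2=\eta$. For small $\eta_0$,

$$|h-\tilde h|\le\eta,\qquad|h'-\tilde h'|\le\kappa\theta,\qquad|t-\tilde t|\le\theta\le\tfrac14.$$

Moreover $h$ varies by at most $\eta$ between $t$ and $\tilde t$.

Call $\xi$ **bad** if one of the following holds:

- **(B1)** For some $s\in[t_b,t]$, we have $h(s)\le2\eta$ and $|h'(s)|\le10\kappa\theta$.
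- **(B2)** We have $t_b\le\theta$ and $|h(0)|\le3\eta$.

These conditions depend only on $\xi$ and $\varepsilon$.

*Claim. If $\xi$ is not bad, then either $t_b=\tilde t_b=0$, or both times are positive and*

$$|t_b-\tilde t_b|\le2\eta/q,\qquad q:=|n(x_b)\cdot v_b|>10\kappa\theta. \tag{4.5}$$

We begin with an observation. Suppose $s\in[t_b,t]$ and $h(s)\le2\eta$. Since (B1) fails, $h'$ stays within $|h'(s)|/5$ of $h'(s)$ on $[s-2\theta,s+2\theta]$. On this interval $|h'|>8\kappa\theta$, and $\tilde h'$ has the same sign as $h'$. If $t_b>0$, this applies at $s=t_b$, where $h'(t_b)=q$.

Now suppose $\tilde t_b>0$ and $\tilde t_b\ge t_b$. Take $s=\min(\tilde t_b,t)$. Then $h(s)\le2\eta$ and $|s-\tilde t_b|\le\theta$. Since $\tilde h'(\tilde t_b)\ge0$, the sign in the observation is positive. Hence $h(s-\theta)<2\eta-8\eta<0$, which forces $s<t_b+\theta$.

Therefore $h$ increases on $[t_b,\tilde t_b]$, and $0\le h(t_b)\le h(\tilde t_b)\le\eta$. Since (B2) fails, $t_b>0$. As $\tilde t_b<t_b+2\theta$, the observation at $t_b$ gives $\tilde t_b-t_b\le2\eta/q$. This proves that $t_b=0$ implies $\tilde t_b=0$, and it proves the upper bound on $\tilde t_b$.

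For the lower bound, let $t_b>0$ and $s_-=t_b-2\eta/q$. On $[s_-,t_b]$ we have $|h|\le3\eta$. Since (B2) fails, $s_->0$. On $[t_b-2\theta,s_-]$ we have $h\le-\frac85\eta$, and hence $\tilde h<0$. But $\tilde t>t_b-2\theta$ and $\tilde h(\tilde t)\ge0$. Thus $\tilde t>s_-$ and $\tilde t_b\ge s_-$. This proves the claim.

**Step 2. A pointwise inequality.** Suppose $\xi$ is not bad. When $t_b>0$, (4.4) and (4.5) give

$$|\xi_b-\tilde\xi_b|<\ell:=C\langle v\rangle\eta/q.$$

Here $\ell\le C\sqrt\eta\le1$. Set $\ell=0$ when $t_b=0$. We compare the two formulas (2.6).

If $t_b=0$, the starting values differ by $\lesssim\varepsilon M(v)$.

If $t_b>0$, write each of the two boundary kernels $k\,(n\cdot u)_+$ as their pointwise minimum plus a remainder. On the support of the minimum, $u$ is outgoing at both wall points. The remainders are controlled by the gradient bound in Lemma 2.1. This yields

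$$\frac{|\mathcal RF(\xi_b)-\mathcal R\tilde F(\tilde\xi_b)|}{m(v)}\lesssim e^{-c|v|^2}\Big(\ell+\int e^{-c_0|u|^2}\frac{G_{\langle u\rangle\ell}(t_b,x_b,u)}{m(u)}(n\cdot u)_+du\Big).$$

The symmetric difference of $[t_b,t]$ and $[\tilde t_b,\tilde t]$ has length at most $\varepsilon+\ell$. The collision terms contribute $\lesssim(\varepsilon+\ell)M(v)$ there.

On the common part of these intervals, put $\hat F(u)=\tilde F(s,\tilde X(s),u+\tilde V(s)-V(s))$. By translation invariance of $Q$, the difference $\zeta(s)=F(s,Z(s))-\tilde F(s,\tilde Z(s))$ satisfies

$$\dot\zeta+\nu[F]\zeta=Q^+(F-\hat F,F)+Q^+(\hat F,F-\hat F)-\nu[F-\hat F]\hat F.$$

Here $F=F(s,X(s),\cdot)$, and everything is evaluated at $V(s)$. We have $\nu[F]\ge0$, $F,\hat F\lesssim M$, and $|F-\hat F|(u)\le G_\eta(s,X(s),u)$ for almost every $u$. So Lemma 2.2 bounds the right side.

When $p=2$, apply Cauchy–Schwarz to the resulting integrals, using that $|w|^{-2}e^{-c|w|^2}$ is integrable on $\mathbb R^3$. Use (4.3) at bad points. For both sets of exponents we obtain

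$$g_\varepsilon(\xi)\lesssim e^{-c|v|^2}\big(\varepsilon^\alpha+1_{\rm bad}(\xi)+J_2(\xi)\big)+J_1(\xi), \tag{4.6}$$

where

$$J_1=\int_{t_b}^te^{-\Lambda(t-s)}\int\frac{e^{-c|V(s)-u|^2}}{|V(s)-u|^\beta}\,g_\eta(s,X(s),u)\,du\,ds,$$

$$J_2=1_{t_b>0,\ q>0}\big(\ell^\alpha+e^{-\Lambda(t-t_b)}\mathsf B_\ell(t_b,x_b)\big).$$

**Step 3. Norms and tubes.** For $t_0\in[0,T]$ and $x_0\in\mathbb R^3$, let

$$w(s)=e^{-\Lambda|s-t_0|/2},\qquad\Sigma_r=\{(s,y)\in[0,T]\times\partial\Omega:|s-t_0|<r,\ |y-x_0|<r\}.$$

Let $\mathcal N$ and $\mathcal N_\partial$ be the least constants such that

$$\int_{(B_r(x_0)\cap\Omega)\times B_1(v_0)}g_\varepsilon(t_0)\,dx\,dv\le\mathcal N\varepsilon^\alpha\psi(t_0,r),\qquad\int_{\Sigma_r}w\,\mathsf B_\varepsilon\,dS\,ds\le\mathcal N_\partial\,\varepsilon^\alpha\psi(t_0,r)$$

for all $t_0,x_0,v_0,r$ and all $\varepsilon\ge\Delta$.

The function $\psi$ increases with $r$, and $\psi(t,sr)\le s^{3-\beta}\psi(t,r)$ for $s\ge1$. To bound $\mathcal N$ and $\mathcal N_\partial$, it therefore suffices to consider $r\le T+1+\operatorname{diam}\Omega$. For such $r$ we have $r^3\lesssim r^{3-\beta}\lesssim\psi(t_0,r)$. By (4.3) and $\Delta>0$, both constants are finite. Also $|\Sigma_r|\lesssim\psi(t_0,r)$ for every $r$.

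We integrate (4.6) over two kinds of sets $S$:

- *Interior:* $S=\{t_0\}\times(B_r(x_0)\cap\Omega)\times B_1(v_0)$, with measure $dx\,dv$. Put $R=r$.
- *Boundary:* $S=\{(t,y,v):(t,y)\in\Sigma_r,\ v\in B_1(v_0),\ n\cdot v>0\}$, with measure $w(t)\,d\Gamma$. Put $R=4\langle v_0\rangle r$.

The letter $P$ denotes a fixed power of $\langle v_0\rangle$, which may change from line to line.

Every trajectory through $S$ belongs to the *tube* of trajectories with $X(t_0)\in B_R(x_0)$ and $V(s)\in B_2(v_0)$ for all $s$. Let $\mathcal T_s\subset\mathbb R^6$ be the section of this tube at time $s$, and put $r_s=R+|s-t_0|$. Then:

- **(T1)** The spatial projection of $\mathcal T_s$ lies in the ball of radius $2r_s$ centred at $x_0+(s-t_0)v_0$.
- **(T2)** Each velocity fibre of $\mathcal T_s$ lies in a ball of radius $CR/r_s$.

The first statement is immediate, and the second follows from (4.1).

A trajectory may meet a boundary set $S$ several times. However, the corresponding intervals $(t_b,t)$ are disjoint, and the entry points are distinct. Finally,

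$$w(t)e^{-\Lambda(t-s)}\le w(s)e^{-\Lambda(t-s)/2}\qquad(s\le t). \tag{4.7}$$

**Step 4. The bad set.** We show that

$$\int_S1_{\rm bad}\lesssim P\varepsilon^\alpha\psi(t_0,r). \tag{4.8}$$

On $S$, the quantities $\kappa$ and $\theta$ vary only by bounded factors. In the boundary case, first discard the points with $n\cdot v\le\kappa\theta$. Their measure is $\lesssim Pr^3\eta$, which is acceptable.

By (2.4), the remaining points on any one trajectory are separated in time by at least $c\theta$. Hence the enlarged intervals $[t_b-\theta,t]$ have bounded overlap. In the interior case there is only one such interval.

If (B1) holds at time $s$, then throughout $[s-\theta,s]$ the trajectory lies in

$$\mathcal G=\{(y,u):|d(y)|\le13\eta,\ |\nabla d(y)\cdot u|\le C\langle v_0\rangle\sqrt\eta\}.$$

The layer $\{|d|\le13\eta\}$ meets a ball of radius $2r_s$ in volume $\lesssim r_s^2\min(\eta,r_s)$. By (T1) and (T2),

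$$|\mathcal T_s\cap\mathcal G|\lesssim P\,\eta r_s^2\Big(\frac R{r_s}\Big)^2\min\Big(\sqrt\eta,\frac R{r_s}\Big)\le P\,\eta^{1+\beta/2}R^{3-\beta}r_s^{\beta-1}.$$

By bounded overlap, invariance of the measure and (2.5), the remaining points satisfying (B1) have measure

$$\lesssim\theta^{-1}\int_{-1}^T|\mathcal T_s\cap\mathcal G|\,ds\lesssim P\eta^{(1+\beta)/2}R^{3-\beta}.$$

If (B2) holds, then $0\in[t_b-\theta,t]$, so each trajectory carries boundedly many of the remaining points of this type. With $r_0=t_0+R$, their measure is

$$\lesssim|\mathcal T_0\cap\{|d|\le3\eta\}|\lesssim R^3\min(\eta/r_0,1)\le\eta^\alpha\psi(t_0,R).$$

This proves (4.8).

**Step 5. Collisions.** By (T2), integrating the kernel of $J_1$ over a velocity fibre of $\mathcal T_s$ gives at most $C(R/r_s)^{3-\beta}e^{-c|u-v_0|^2}$. Cover the $u$-space by unit balls. Use (T1), (4.7) and the disjointness of the intervals $(t_b,t)$. Then

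$$\int_SJ_1\lesssim\mathcal N\eta^\alpha\int_0^Tw(s)\Big(\frac R{r_s}\Big)^{3-\beta}\psi(s,2r_s)\,ds\lesssim\Lambda^{-1}\mathcal N\varepsilon^\alpha\psi(t_0,R). \tag{4.9}$$

The last inequality uses $s+r_s\ge t_0+R$. No factor $P$ appears here.

**Step 6. Re-emission from the wall.** By (2.5) and (4.7), $\int_SJ_2$ is bounded by an integral over the entry points $(s,y,u)$ in the tube, with measure $w(s)\,q\,du\,dS\,ds$ and $q=|n\cdot u|$. For integers $i,j\ge0$, consider the piece

$$2^iR\le r_s<2^{i+1}R,\qquad2^{-j-1}<\frac q{3\langle v_0\rangle}\le2^{-j}.$$

On this piece, $(s,y)\in\Sigma_{C\langle v_0\rangle2^iR}$ and $\ell\le C2^j\eta$. The last scale is at least $\Delta$. By (T2), the set of admissible $u$ has measure

$$\lesssim P\,2^{-2i}\min(2^{-i},2^{-j})\le P\,2^{-11i/4}2^{-j/4}.$$

Let $\chi_j$ be an upper bound for the factor $e^{-\Lambda(t-t_b)/2}$ left over from (4.7). In the interior case take $\chi_j=1$. In the boundary case, (2.4) gives $t-t_b\ge2q/\kappa$, so we may take $\chi_j\lesssim P(2^j/\Lambda)^{1/8}$.

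By the monotonicity of $\mathsf B_\ell$ in $\ell$ and the definition of $\mathcal N_\partial$, the piece contributes

$$\begin{aligned}&\lesssim P\,2^{-j}\cdot2^{-11i/4}2^{-j/4}\cdot(2^j\varepsilon)^\alpha\,2^{(3-\beta)i}\psi(t_0,r)\,(1+\chi_j\mathcal N_\partial)\\&\le P\,2^{-i/4}2^{-j/4}\,\varepsilon^\alpha\psi(t_0,r)\,(1+\chi_j\mathcal N_\partial).\end{aligned}$$

Summing over $i$ and $j$ gives

$$\int_SJ_2\lesssim P\varepsilon^\alpha\psi(t_0,r)\times\begin{cases}1+\mathcal N_\partial&\text{(interior)},\\1+\Lambda^{-1/8}\mathcal N_\partial&\text{(boundary)}.\end{cases} \tag{4.10}$$

**Step 7. Conclusion.** Insert (4.8)–(4.10) into (4.6). In the interior case, every factor $P$ is absorbed by $e^{-c|v|^2}$.

To estimate $\mathsf B_\varepsilon$, apply the boundary case at scale $2\langle v_0\rangle\varepsilon$ and sum over a lattice of centres $v_0$. The Gaussian in the definition of $\mathsf B_\varepsilon$ absorbs all powers of $\langle v_0\rangle$. Thus, with $C_T=C(1+T)^C\ge1$,

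$$\mathcal N\le C_T(1+\Lambda^{-1}\mathcal N+\mathcal N_\partial),\qquad\mathcal N_\partial\le C_T(1+\Lambda^{-1}\mathcal N+\Lambda^{-1/8}\mathcal N_\partial).$$

Take $\Lambda=(4C_T)^8$. Since both constants are finite, we get $\mathcal N\lesssim1$. Finally, $(\int G_\varepsilon\,dv)^p\lesssim e^{\Lambda t}\int m\,g_\varepsilon\,dv$. Summing over unit velocity balls proves the proposition. ∎

**Corollary 4.2.** *Under (4.2), for $0<t\le T$,*

$$\|F(t)-\tilde F(t)\|_{L^1}\le M_T\Delta,\qquad\|\mathbf E[F](t)-\mathbf E[\tilde F](t)\|_\infty\le M_T\Phi(\Delta), \tag{4.11}$$

$$\|\rho_F(t)\|_{C^{1/8}(\bar\Omega)}\le M_Tt^{-1/8}. \tag{4.12}$$

*Proof.* Take $p=1$ and $\varepsilon=\Delta$. Since $|F-\tilde F|\le G_\Delta$ almost everywhere,

$$\int_{B_r\cap\Omega}\int|F-\tilde F|\,dv\,dx\le M_T\Delta r^2.$$

This gives the $L^1$ bound. In (2.1), the region $|x-y|<\Delta$ contributes $O(\Delta)$, because the densities are bounded. There are $O(\log(e+1/\Delta))$ remaining dyadic shells, and each contributes at most $M_T\Delta$. This proves (4.11).

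For (4.12), take $\tilde F=F$ and $\tilde E=E$, so that every $\Delta>0$ is allowed. For almost all $x,x'\in B_r\cap\Omega$,

$$|\rho_F(t,x)-\rho_F(t,x')|\le\int G_{2r}(t,x,v)\,dv.$$

The case $p=2$ therefore gives

$$\int_{B_r\cap\Omega}|\rho_F-(\rho_F)_{B_r\cap\Omega}|^2dx\le M_T\,t^{-1/4}r^{3+1/4}.$$

Campanato's characterization of Hölder spaces yields (4.12). ∎

## 5. Proof of Theorem 1

We prove existence in a form that also allows continuation.

**Lemma 5.1.** *Let $F$ solve (1.1)–(1.3) on $[0,T_0]$ with a datum satisfying (1.5). The case $T_0=0$ is allowed. Suppose*

$$T_0\le K,\qquad\|F\|_{[0,T_0]}\le K,\qquad\Theta_E(T_0)\le\tfrac18.$$

*Then $F$ extends to $[0,T_0+\tau]$, for some $\tau=\tau(K,A)\in(0,1]$, with $\|F\|_{[0,T_0+\tau]}\le C_*K$ and $\Theta_E(T_0+\tau)\le\frac14$. If $T_w=1$, then also*

$$\|F-\mu\|_{[T_0,T_0+\tau]}\le2C_*\|(F(T_0)-\mu)/m_{T_0}\|_\infty. \tag{5.1}$$

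*Proof.* Let $E^0=E$ on $[0,T_0]$ and $E^0=0$ afterwards. Given $E^i$, use Lemma 3.1 to extend $F$ to a solution $F^i$ in the field $E^i$. Put $E^{i+1}=\mathbf E[F^i]$.

The constant $C_*$ does not depend on the size of the field. So, for small $\tau$, induction gives $\|F^i\|_{[0,T_0+\tau]}\le C_*K$, and the fields are admissible uniformly in $i$.

Suppose $\Theta_{E^i}(T_0+\tau)\le\frac14$. Apply (4.12) on $[0,T_0+\tau]$, and then (2.2). This gives $\operatorname{Lip}E^{i+1}(t)\le C_{K,A}t^{-1/8}$. Since $E^{i+1}=E$ on $[0,T_0]$,

$$\Theta_{E^{i+1}}(T_0+\tau)\le\tfrac18+C_{K,A}\tau^{7/8}\le\tfrac14$$

for small $\tau$. Thus this bound holds for all $i$.

Let $y(t)=\limsup_{i,j\to\infty}\int_0^t\|E^i-E^j\|_\infty ds$. Applying (4.11) on each interval $[0,s]$ and using Fatou's lemma gives

$$y(t)\le C\int_0^t\Phi(y(s))\,ds.$$

Since $\int_0^1ds/\Phi(s)=\infty$, Osgood's lemma gives $y=0$. Hence $E^i$ converges in $L^1_tL^\infty_x$ to an admissible field $E$, and $\Theta_E(T_0+\tau)\le\frac14$ by Fatou's lemma.

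Extend $F$ by Lemma 3.1 in this limiting field. By (4.11), $\mathbf E[F^i]\to\mathbf E[F]$. Therefore $E=\mathbf E[F]$.

Finally, (5.1) follows from (3.1) and $\|E(t)\|_\infty\lesssim\|(F(t)-\mu)/m_t\|_\infty$, after decreasing $\tau$. ∎

The case $T_0=0$, together with (4.12), proves the existence and regularity assertions of Theorem 1.

For uniqueness and stability, let $F$ be a solution with a datum (1.5) and $\Theta_E(T)\le\frac14$. Let $\tilde F$ be any solution as in the theorem, with $\delta>0$. Put

$$\Delta(t)=\delta+\int_0^t\|E-\tilde E\|_\infty ds.$$

After decreasing $b$ if necessary, (4.2) holds on $[0,t]$ with $\Delta=\Delta(t)$. By (4.11), $\Delta'\le C\Phi(\Delta)$, and so

$$\Delta(t)\le C\delta^{\exp(-Ct)}.$$

A second application of (4.11) gives (1.6). If the data agree, let $\delta\to0$. ∎

## 6. Proof of Theorem 2

In this section $T_w=1$ and $\frac14<b_1<b_0<\frac12$. For a solution on $[0,T]$, put

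$$f=F-\mu,\qquad H=e^{\lambda t}|f|/m_t,\qquad H^*=\sup H,\qquad H_0=\|f(0)/m_0\|_\infty.$$

We set $H=0$ off $D_F$.

**Proposition 6.1.** *There are $\lambda,\delta_1,C>0$, independent of $T$, with the following property. If a solution has mass $|\Omega|$, $\Theta_E(T)\le\frac14$ and $H^*\le\delta_1$, then $H^*\le CH_0$.*

The proof occupies §6.1 and §6.2, where all constants are independent of $T$.

### 6.1. Decay in $L^2$

Write $f=\mu h$ and $[g]=\int g\mu\,dv$. Let $\|\cdot\|$ be the norm of $L^2(\mu\,dv\,dx)$. Decompose

$$h=a+j\cdot v+\vartheta\,\frac{|v|^2-3}2+h^\perp,$$

with $h^\perp$ orthogonal to the collision invariants. Then $\int_\Omega a=0$.

Let $Lh=-\mu^{-1}(Q(\mu,\mu h)+Q(\mu h,\mu))$. We use the following classical facts [6]. The operator $L$ is symmetric and annihilates the collision invariants. It satisfies $[hLh]\ge c[(h^\perp)^2]$, and $\langle v\rangle^{-1}L$ is bounded on $L^2(\mu)$.

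The equation for $f$ is

$$(\partial_t+v\cdot\nabla_x+E\cdot\nabla_v)f=-\mu Lh+E\cdot v\,\mu+Q(f,f). \tag{6.1}$$

Since $b_1>\frac14$, all the integrals below converge. Every cubic term in them is $O(\mathsf r)$, where $\mathsf r=(H^*)^3e^{-3\lambda t}$.

**Dissipation at the wall.** Identify the incoming and outgoing half-spaces by reflection. The normalized measure $\mu|n\cdot v|\,dv$ is the law of $(W_\parallel,|W_\perp|)$, where $W_\parallel$ and $W_\perp$ are independent standard Gaussian vectors in $\mathbb R^2$.

By the symmetry of $k\mu$, the incoming value of $h$ at $v$ is $\int k(x,v,u)h(u)(n\cdot u)_+du$. In polar coordinates for $W_\perp$, this is exactly the Mehler operator on $\mathbb R^4$ with correlations

$$1-r_\parallel,\quad1-r_\parallel,\quad\sqrt{1-r_\perp},\quad\sqrt{1-r_\perp},$$

restricted to functions radial in $W_\perp$. The Hermite polynomials diagonalize this operator, and the eigenvalues are products of powers of the correlations. So it preserves means, and its norm on functions of mean zero is at most

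$$\varrho=\max(|1-r_\parallel|,\sqrt{1-r_\perp})<1.$$

Let $\bar h(t,x)$ be the common mean of the incoming and outgoing traces. Then

$$[h^2\,n\cdot v]\ge(1-\varrho^2)\,[(h-\bar h)^2(n\cdot v)_+]\ge c\,[(h-\bar h)^2|n\cdot v|].$$

Define

$$\mathcal D^2=\|h^\perp\|^2+\int_{\partial\Omega}[(h-\bar h)^2|n\cdot v|]\,dS.$$

The continuity equation with zero wall flux gives $\frac12\frac d{dt}\|E\|^2=-\int_\Omega E\cdot j$, for either condition on $\phi$. Green's formula for $f^2/\mu$ then gives

$$\frac12\frac d{dt}\big(\|h\|^2+\|E\|^2\big)+c\mathcal D^2\le C\mathsf r. \tag{6.2}$$

**The fluid variables.** Solve

$$-\Delta\phi_\vartheta=\vartheta,\qquad-\Delta U-\nabla\operatorname{div}U=j,\qquad-\Delta\phi_a=a,$$

with $\phi_\vartheta=0$, $U=0$ and $\partial_n\phi_a=0$ on $\partial\Omega$, and $\int\phi_a=0$. The $H^2$ norm of each solution is bounded by the $L^2$ norm of its right side. The moment equations of (6.1), together with the energy estimates for these elliptic problems, give

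$$\begin{aligned}\|\partial_t\nabla\phi_a\|&\le\|j\|,\\ \|\partial_t\nabla\phi_\vartheta\|&\lesssim\|j\|+\mathcal D+\|E\cdot j\|,\\ \|\partial_t\nabla U\|&\lesssim\|a\|+\|\vartheta\|+\mathcal D+\|aE\|.\end{aligned} \tag{6.3}$$

Here we used $\|E\|\lesssim\|a\|$.

Take the test functions

$$\psi_\vartheta=(|v|^2-5)\,v\cdot\nabla\phi_\vartheta,\qquad\psi_j=\sum_{i,l}(v_iv_l-\delta_{il})\partial_iU_l,\qquad\psi_a=v\cdot\nabla\phi_a,$$

and put $I_\bullet=\int_\Omega[h\psi_\bullet]\,dx$. Their coefficients lie in $H^1_{t,x}$, so Green's formula applies by density.

Each test function satisfies $[\psi_\bullet\,n\cdot v]=0$ on the wall. We may therefore replace $h$ by $h-\bar h$ in the boundary terms. By the trace theorem, these terms are $O(\mathcal D\|\vartheta\|)$, $O(\mathcal D\|j\|)$ and $O(\mathcal D\|a\|)$ respectively. The terms containing $Lh$, and the transport terms containing $h^\perp$, satisfy the same bounds.

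Computing Gaussian moments, the fluid part of $h$ contributes to $\int[h\,v\cdot\nabla_x\psi_\bullet]$ the amounts

$$-5\|\vartheta\|^2,\qquad-\|j\|^2,\qquad-\int a(a+\vartheta),$$

respectively. The source $E\cdot v\,\mu$ contributes $0$, $0$ and $-\|E\|^2$.

For the terms containing $\partial_t\psi_\bullet$, use (6.3) and two moment identities. The moment $[(|v|^2-5)vh]$ depends only on $h^\perp$, and so does $[(v_iv_l-\delta_{il})h]-\vartheta\delta_{il}$. We obtain

$$\begin{aligned}\dot I_\vartheta&\le-5\|\vartheta\|^2+C\mathcal D(\|\vartheta\|+\|j\|+\mathcal D)+C\mathsf r,\\ \dot I_j&\le-\|j\|^2+C\mathcal D\|j\|+C(\|\vartheta\|+\mathcal D)(\|a\|+\|\vartheta\|+\mathcal D)+C\mathsf r,\\ \dot I_a&\le-\|a\|^2+C\|a\|(\|\vartheta\|+\mathcal D)+\|j\|^2+C\mathsf r.\end{aligned}$$

For small $\epsilon>0$, the functional

$$\mathcal E=\tfrac12(\|h\|^2+\|E\|^2)+\epsilon^4I_\vartheta+\epsilon^6I_j+\epsilon^7I_a$$

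is comparable to $\|h\|^2$. Write its derivative in the variables $\mathcal D$, $\epsilon^2\|\vartheta\|$, $\epsilon^3\|j\|$ and $\epsilon^{7/2}\|a\|$. The negative terms then have coefficients of order one, and every other quadratic term has coefficient $O(\epsilon^{1/2})$. Fixing $\epsilon$ small gives

$$\dot{\mathcal E}+c_1\mathcal E\le C\mathsf r.$$

Now fix $\lambda=\frac12\min(c_1,\inf\nu[\mu])>0$. Then $e^{2\lambda t}\|h(t)\|^2\lesssim H_0^2+(H^*)^3$.

Finally, apply Green's formula to $h^2\mu\,(\nabla d\cdot v)\langle v\rangle^{-3}$. Its interior terms are $O(\|h\|^2+\mathsf r)$. Hence

$$\mathcal Y^2:=\sup_{t\le T}e^{2\lambda t}\Big(\|h(t)\|^2+\int_{(t-1)_+}^t\int_{\partial\Omega}\big[h^2(n\cdot v)^2\langle v\rangle^{-3}\big]dS\,ds\Big)\lesssim H_0^2+(H^*)^3. \tag{6.4}$$

### 6.2. From $L^2$ to $L^\infty$

Put $\mathcal Z=H_0+(H^*)^2+\mathcal Y$. Call a quantity *negligible* if, for every $\epsilon>0$, it is at most $\epsilon H^*+C_\epsilon\mathcal Z$, with $C_\epsilon$ independent of $F$ and $T$. If for every $\epsilon$ a quantity is bounded by $\epsilon H^*$ plus a negligible one, then it is itself negligible. We show that $H^*$ is negligible.

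We have $\|E(t)\|_\infty\lesssim\delta_1e^{-\lambda t}$. For small $\delta_1$, (3.2) therefore shows that $m_s(V(s))$ is nondecreasing. Integrate (6.1) along trajectories with the damping $\nu[\mu]\simeq\langle v\rangle^\gamma$. Lemmas 2.1 and 2.2 give

$$H(\xi)\lesssim\mathcal Z+\sup_se^{\lambda s}\|E(s)\|_\infty+1_{t_b>0}\,e^{-\lambda(t-t_b)}\mathcal A(t_b,x_b)+\mathcal C(\xi), \tag{6.5}$$

where

$$\mathcal A(s,y)=\int e^{-c_0|u|^2}H(s,y,u)(n\cdot u)_+du,$$

$$\mathcal C(\xi)=\int_{t_b}^te^{-\lambda(t-s)}\int\mathbf k(V(s),u)H(s,X(s),u)\,du\,ds.$$

Let $W_N(s,y)=\int_{|u|\le N}H(s,y,u)\,du$. In $\mathcal C$, remove the regions $|V|>N$, $|u|>2N$, $|V-u|<1/N$ and $s>t-1/N$. This gives

$$\mathcal C(\xi)\lesssim\frac{H^*}N+N\int_{t_b}^t1_{s<t-1/N}\,e^{-\lambda(t-s)}W_{2N}(s,X(s))\,ds. \tag{6.6}$$

*(i) The field term in (6.5) is negligible.* Indeed, (2.1) gives $\|E\|_\infty\lesssim r\|a\|_\infty+C_r\|a\|$ for every $r>0$.

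*(ii) For each $N'$, $\sup_{t,\,x\in\bar\Omega}\int_{|v|\le N'}\mathcal C(t,x,v)\,dv$ is negligible.* On the wall, the integral is over outgoing $v$.

For $s<t-1/N$, (4.1) shows that the image of Lebesgue measure under $v\mapsto X(s)$ has density at most $CN^3$. Also $\int_\Omega W_{2N}(s,y)\,dy\le C_N\mathcal Y$. Now integrate (6.6) in $v$ and take $N$ large.

*(iii) $\sup\mathcal A$ is negligible.* Fix $(t,y)$ on the wall. The velocities with $|u|>N$ or $n\cdot u<1/N$ contribute $o(1)H^*$ to $\mathcal A(t,y)$ as $N\to\infty$. For the other velocities insert (6.5). By (i) and (ii), only its wall term remains to be estimated.

For these velocities, $t_b>0$ implies $t-t_b\ge c_N$, by (2.4). Suppose two of them, $u$ and $u'$, have entry points $(t_b,x_b)$ at distance $r$ from each other. At the first of the two entry times, their positions differ by at most $CNr$. So (4.1) gives $|u-u'|\le C_Nr$.

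Thus $u$ is a Lipschitz function of its entry point, which lies in the three-dimensional manifold $[0,T]\times\partial\Omega$. The image of $du$ is therefore at most $C_N\,dS\,ds$. The wall term is bounded by

$$C_N\int_0^te^{-\lambda(t-s)}\int_{\partial\Omega}\mathcal A(s,y')\,dS\,ds.$$

This is negligible: remove large velocities from $\mathcal A$, then apply Cauchy–Schwarz and the definition of $\mathcal Y$ on each unit time interval.

*(iv) Conclusion.* Integrating (6.5) over $|v|\le N$ and using (i)–(iii) shows that $\sup W_N$ is negligible for each $N$. By (6.6), $\sup\mathcal C$ is negligible. By (6.5), so is $H^*$.

Taking $\epsilon=\frac12$ and using (6.4), we obtain

$$H^*\lesssim H_0+(H^*)^{3/2}+(H^*)^2.$$

For small $\delta_1$, this proves Proposition 6.1. ∎

### 6.3. Continuation

Let $F_0$ be as in Theorem 2. Consider a solution on $[0,T]$ with

$$H^*\le\delta_1,\qquad\Theta_E(T)\le\tfrac14. \tag{6.7}$$

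Proposition 6.1 gives $H^*\le C_1\delta$. Apply (4.12) on $[0,t]$. With $C_A$ independent of $T$ and $\delta$, we then have

$$\|\rho_F(t)-1\|_\infty\le C\delta e^{-\lambda t},\qquad\|\rho_F(t)\|_{C^{1/8}}\le t^{-1/8}\exp\big(C_A(1+t)^{C_A}\big).$$

In (2.3), choose

$$l^{1/8}=\delta e^{-\lambda t}\min(t,1)^{1/8}\exp\big(-C_A(1+t)^{C_A}\big).$$

After enlarging $C_A$, this gives

$$\operatorname{Lip}E(t)\le C_A\,\delta e^{-\lambda t}\big(|\log\delta|+|\log t|+(1+t)^{C_A}\big).$$

Hence $\Theta_E(T)\le C_A'\,\delta(1+|\log\delta|)$, uniformly in $T$. For small $\delta_0$, (6.7) therefore improves to

$$H^*\le C_1\delta,\qquad\Theta_E(T)\le\tfrac18. \tag{6.8}$$

Lemma 5.1 now extends the solution to $[0,T+\tau]$. By (5.1), the extension satisfies $H^*\le2C_*e^\lambda C_1\delta\le\delta_1$ if $\delta_0$ is small. So it satisfies (6.7), and hence (6.8).

Start from $T=0$. The step $\tau$ is bounded below as long as $T$ stays bounded, so the solution is global and (6.8) holds for all $T$. This gives the decay estimate.

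Since $\Theta_E(T)\le\frac18$ for every $T$, the argument at the end of §5 gives uniqueness and (1.6) on every bounded interval. ∎

**Remark.** With $E\equiv0$, only Lemma 3.1 and the proof of Proposition 6.1 are needed. They give global existence and exponential decay for the Boltzmann equation with any isothermal CL wall. The data need only be nonnegative, have mass $|\Omega|$, and be close to $\mu$ in the weighted supremum norm. For isothermal walls, this removes the restriction on the accommodation coefficients in [8].
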